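\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Semismall resolutions of symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exam}[Thm]{Example}
\def\C{{\mathbf C}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\HH{{\mathbf H}}
\def\PP{{\mathbf P}}
\def\Sing{\mathrm{Sing}}
\def\ord{\mathrm{ord}}
\def\codim{\mathrm{codim}}

\begin{document}
\maketitle

\section{Introduction}

Let $Y$ be a symplectic variety in the sense of Beauville [Be]. Thus $Y$ is normal, and its smooth part has a symplectic form which extends to a regular 2-form on any resolution $\pi: X \to Y$. The resolution is called {\em symplectic} if the extended form is non-degenerate, or equivalently if $\pi$ is crepant. By Kaledin [Ka, Lemma 2.11], a symplectic resolution is {\em semismall}:
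$$ \dim X \times_Y X = \dim Y $$
(see [Fu 2, \S 3] for earlier partial results). Semismallness is the basis of Springer theory [B-M]. It also gives obstructions to symplectic resolutions, such as Verbitsky's theorem on quotient singularities [Ve].

A semismall resolution need not be symplectic, since one may blow up a smooth subvariety of codimension 2 in a symplectic manifold. The converse of Kaledin's theorem is therefore a question of existence:
\begin{center}
{\em if $Y$ has a semismall resolution, does it have a symplectic resolution?}
\end{center}
The usual way to exclude symplectic resolutions is to prove that $Y$ is $\Q$-factorial and terminal, as in [K-L-S]. This does not exclude semismall resolutions, because a factorial terminal singularity can have one (Example 4.6). Verbitsky's argument does apply to semismall resolutions, but it sees only the fundamental group of the smooth locus.

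We shall answer the question affirmatively for all symplectic varieties. In fact the inequality $\dim X \times_Y X \leq \dim Y + 1$ already suffices, and this bound is sharp. Our main theorem (Theorem 4.1) says that, under this inequality, the minimal model program for $X$ over $Y$ ends with a smooth variety $X'$. When $\pi$ is semismall, it also shows that the direct image of $\Q_{X'}$ on $Y$ is a direct summand of $R\pi_*\Q_X$, and a proper one unless $\pi$ is symplectic.

The intermediate steps of the program may be singular, and we do not follow them. We show instead that a singularity of $X'$ would force a large fiber on $X$. This reduces to a property of isolated symplectic singularities of dimension $2k$: they carry a divisorial valuation of log discrepancy at most $k$ (Proposition 3.3). To prove it we rely on a recent theorem of Odaka [Od], which builds on Namikawa--Odaka [N-O] and Xu--Zhuang [X-Z] and presents the singularity as a hyperk\"ahler cone. Li--Li [L-L] have applied that theorem to isolated singularities which do have symplectic resolutions.

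The closest earlier bound is due to Li--Zhou [L-Z]. They express the minimal log discrepancy of an isolated Fano cone through the weights of the isotropy groups, and they bound it by the dimension, here $2k$, by means of orbifold rational curves. Our weight computation in Proposition 3.3 is a case of their formula, and like them we use a form of Mori's bend-and-break. To reach $k$ we deform the double cover of one twistor line and estimate a period of the Liouville form (Proposition 3.1). On smooth contact Fano manifolds, rational curves transverse to the contact distribution, such as twistor lines, are used in [H-L-W] to prove homogeneity.

{\bf Notation}. Varieties are quasi-projective over $\C$. A {\em resolution} is a projective birational morphism from a smooth variety; it need not be an isomorphism over the smooth locus. For a resolution $\pi: X \to Y$ and an irreducible closed subset $Z \subset X$, we put
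$$ d(Z) := 2\dim Z - \dim \pi(Z). $$
The maximum of $d(Z)$ is $\dim X \times_Y X$. We call $Z$ {\em $\pi$-relevant} if $d(Z) = \dim Y$. The group of $m$-th roots of unity is $\mu_m$, and $\Delta$ is a sufficiently small disc around $0 \in \C$.

\section{Symplectic singularities and hyperk\"ahler cones}

A normal variety is symplectic if and only if it has rational Gorenstein singularities and its smooth part has a symplectic form ([Be], [Na]). The form defines a Poisson bracket on the structure sheaf. By [Ka, Theorem 2.3], each irreducible component of the singular locus is a Poisson subvariety on which the bracket is generically non-degenerate. In particular its codimension is even. We recall the standard consequence.

\begin{Lem}
Let $V$ be a symplectic variety, and let $S$ be an irreducible component of $\Sing(V)$ of dimension $2l$ and codimension $2k$. For a general point $s \in S$ there are a symplectic variety $T$ of dimension $2k$ with $\Sing(T) = \{s\}$ and an isomorphism of analytic germs
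$$ (V,s) \cong (T,s) \times (\C^{2l},0) $$
which takes $S$ to $\{s\} \times \C^{2l}$.
\end{Lem}

{\em Proof}. Take regular functions $g_1, \dots, g_{2l}$ near $s$ which vanish at $s$ and restrict to local coordinates on $S$. Let $T$ be the subscheme which they define. The matrix $(\{g_i,g_j\})$ is invertible near $s$. Hence suitable combinations $\partial_j$ of the Hamiltonian vector fields of the $g_i$ satisfy $\partial_j g_i = \delta_{ij}$. Integrating the $\partial_j$ one after another gives the product decomposition.

Near $s$ we have $\Sing(V) = S$. So, after shrinking, $T$ is normal with rational Gorenstein singularities, and $\Sing(T) = \{s\}$. The symplectic form of $V$ is non-degenerate on $T - \{s\}$ because $(\{g_i,g_j\})$ is invertible. \qed
\vspace{0.2cm}

We need only the isolated case of Odaka's theorem [Od, \S 1].

\begin{Thm}
Let $s \in T$ be an isolated singular point of a symplectic variety. Then the analytic germ $(T,s)$ is isomorphic to the germ at the vertex of a normal affine cone $(C,0)$ with the following properties.

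(i) The manifold $C^\circ := C - \{0\}$ has a hyperk\"ahler structure $(g,I,J,K)$, where $I$ is the given complex structure and $g = dr^2 + r^2 g_L$ is the cone metric over a compact manifold $L$.

(ii) The ring $\C[C]$ is generated by eigenfunctions $h_1, \dots, h_N$ of $\xi := r\partial_r$ with positive eigenvalues $d_1, \dots, d_N$.
\end{Thm}

Let $\dim C = 2k$. We review the action of the quaternions on such a cone (cf. [Sw]). The tangent bundle of $C^\circ$ is a left $\HH$-module through $I,J,K$. For the Levi-Civita connection we have $\nabla \xi = \mathrm{id}$, and so
\begin{equation}
\nabla_\eta (a\xi) = a\eta \qquad (a \in \HH)
\end{equation}
for every tangent vector $\eta$. It follows that $[a\xi, b\xi] = (ba-ab)\xi$. The fields $a\xi$ are complete because $L$ is compact. Since $\HH^* = \HH - \{0\}$ is simply connected, they integrate to a left action of $\HH^*$ on $C^\circ$.

The subgroup $\C^* \subset \HH^*$ acts by $h_i(t \cdot p) = t^{d_i}h_i(p)$. In particular the $d_i$ are integers. We embed $C$ in $\C^N$ by the $h_i$, and $t \cdot p$ always denotes this weighted action.

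Let $\omega$ be the parallel holomorphic symplectic form of the hyperk\"ahler structure. By (1), $t^*\omega = t^2\omega$. Let $E$ be the holomorphic vector field generating the $\C^*$-action, and put
$$ \lambda := \tfrac12 \iota_E \omega. $$
Since $\lambda(E) = 0$, the pull-back of $\lambda$ by the action map $\C^* \times C^\circ \to C^\circ$ is $t^2\lambda$, with no term in $dt$.

Identify $\HH$ with $\C^2$ by $(u,v) \mapsto u + vj$. The next lemma is the cone version of the usual description of twistor lines and their normal bundles [H-K-L-R].

\begin{Lem}
Let $x \in C^\circ$ be fixed by $\mu_m \subset \C^*$. Define $\psi: \C^2 - \{0\} \to C^\circ$ by $\psi(u,v) := (u+vj)\cdot x$.

(i) The map $\psi$ is holomorphic, $\psi(tu,tv) = t\cdot\psi(u,v)$, and $\psi^*\omega = c\,du \wedge dv$ with a constant $c \neq 0$.

(ii) For $\zeta \in \mu_m$ we have $\psi(\zeta u, \zeta^{-1}v) = \psi(u,v)$.

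(iii) The bundle $\psi^*T_{C^\circ}$ has a frame of parallel sections. Every parallel section $e$ is holomorphic and satisfies
$$ t_*\, e(u,v) = t\, e(tu,tv) \qquad (t \in \C^*). $$
\end{Lem}

{\em Proof}. (i): The differential of $\psi$ at $q \in \HH^*$ sends $aq$ to $a\xi$. It is therefore $\HH$-linear and injective. Hence $\psi$ is holomorphic and $\psi^*\omega$ does not vanish. The coefficient of $\psi^*\omega$ is a holomorphic function on $\C^2 - \{0\}$, homogeneous of degree $0$, so it is constant.

(ii): This follows from $(u+vj)\zeta = \zeta u + \zeta^{-1}vj$ and $\zeta \cdot x = x$.

(iii): By (1), the curvature satisfies $R(\eta,\eta')(a\xi) = 0$. By the symmetry of the curvature tensor, $R(a\xi,\cdot) = 0$. Thus $\psi^*T_{C^\circ}$ is flat, and it has a parallel frame because $\C^2 - \{0\}$ is simply connected. Parallel sections are holomorphic because $g$ is K\"ahler.

Let $a \in \C$. By (1), the field $\eta(s) := \exp(sa)_*\, e(q)$ along the curve $s \mapsto \psi(\exp(sa)q)$ satisfies $\nabla_s \eta = a\eta$. So $\exp(-sa)\eta(s)$ is parallel, which is the stated formula. \qed

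\section{Maximal isotropy and twistor lines}

In this section $C$ is a cone as in Theorem 2.2; in particular its vertex is a singular point. The stabilizers of the $\C^*$-action on $C^\circ$ are finite, of order at most $\max d_i$. Let $m$ be the {\em largest} of their orders, and choose $x \in C^\circ$ with stabilizer $\mu_m$.

We have $m \geq 2$. Indeed, if $m = 1$, then $P := C^\circ/\C^*$ is a smooth projective variety of dimension $2k-1$, and $C$ is the normal cone over $P$ for an ample line bundle $A$. The form $\iota_E \omega^k$ trivializes $K_P \otimes A^{2k}$. By Kobayashi--Ochiai [K-O], $(P,A) \cong (\PP^{2k-1}, \mathcal{O}(1))$. Then $C$ is smooth, contrary to our assumption.

\begin{Prop}
The character $\zeta \mapsto \zeta$ of $\mu_m$ does not occur in the tangent space $T_xC$.
\end{Prop}

\begin{Rem}
It is essential that the singularity is isolated. The cone $(\C^2/\pm 1) \times \C^2$ has $m = 2$, and the character occurs at every smooth point of $(\C^2/\pm 1) \times \{0\}$.
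\end{Rem}

{\em Proof of Proposition 3.1}. Let $\psi$ be as in Lemma 2.3. Then $\psi(1,0) = x$, and $y := \psi(0,1)$ is also fixed by $\mu_m$. Let $\mathcal{F}$ be the set of maps $f = (f_1, \dots, f_N): \C^* \to C$ of the form
$$ f_i(z) = \sum_{|j| \leq d_i} a_{ij}z^j, \qquad a_{i,d_i} = h_i(x), \quad a_{i,-d_i} = h_i(y), $$
such that $a_{ij} = 0$ unless $m$ divides $j$. It is a closed algebraic subset of the affine space with coordinates $a_{ij}$, $|j| < d_i$. Its members are allowed to pass through the vertex. By Lemma 2.3, (i) and (ii), it contains
$$ f_0(z) := \psi(z,z^{-1}). $$

Suppose that the character occurs in $T_xC$. We shall show that $\mathcal{F}$ has positive dimension at $f_0$ (STEP 1). We then define a holomorphic function $\rho$ on $\mathcal{F}$ with $\rho(f_0) \neq 0$ (STEP 2), and we show that $\rho$ tends to $0$ at infinity (STEP 3). These facts contradict the maximum principle on the normalization of an irreducible closed curve in $\mathcal{F}$ through $f_0$.
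\vspace{0.15cm}

STEP 1: Let $\mathcal{M}$ be the scheme of morphisms $\Phi: \C^2 - \{0\} \to C^\circ$ such that
$$ \Phi(tu,tv) = t^2 \cdot \Phi(u,v), \qquad \Phi(1,0) = x, \quad \Phi(0,1) = y. $$
These are the sections, with prescribed values at two points, of the smooth fibration
$$ ((\C^2 - \{0\}) \times C^\circ)/\C^* \to \PP^1, $$
where $t \in \C^*$ acts by $(u,v,p) \mapsto (tu,tv,t^2\cdot p)$. One such section is $\Phi_0(u,v) := \psi(u^2,v^2)$.

Let $e_1, \dots, e_{2k}$ be a parallel frame of $\psi^*T_{C^\circ}$. By Lemma 2.3, (iii), the local sections of the normal bundle of $\Phi_0$ are the fields $\sum_\nu c_\nu(u,v)\,e_\nu(u^2,v^2)$ with $c_\nu$ homogeneous of degree $2$. So the normal bundle is $\mathcal{O}(2)^{\oplus 2k}$. It becomes trivial after twisting by the ideal of the two points. Hence $\mathcal{M}$ is smooth at $\Phi_0$ (cf. [Ko, II.1.7]), and its tangent vectors there are the fields $uv\,e(u^2,v^2)$ with $e$ parallel.

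To $\Phi \in \mathcal{M}$ we attach the map $f(z) := z^{-1}\cdot\Phi(z,1)$, which determines $\Phi$. Each $h_i \circ \Phi$ is a binary form of degree $2d_i$. So $f$ satisfies all the conditions defining $\mathcal{F}$, except possibly the divisibility of the exponents by $m$. The group $\mu_m$ acts on $\mathcal{M}$ by $f(z) \mapsto f(\zeta z)$, because it fixes $x$ and $y$. Its fixed locus maps injectively to $\mathcal{F}$, and $\Phi_0$ goes to $f_0$. The fixed locus of a finite group on a smooth variety is smooth, with the invariant vectors as its tangent space. It is therefore enough to find a non-zero invariant tangent vector at $\Phi_0$.

In terms of $f$, the vector $uv\,e(u^2,v^2)$ is the field
$$ (z^{-1})_*\bigl(z\,e(z^2,1)\bigr) = e(z,z^{-1}) $$
along $f_0$. By our assumption there is a parallel section $e \neq 0$ with $\zeta_*e(1,0) = \zeta\, e(1,0)$ for $\zeta \in \mu_m$. Lemma 2.3, (iii) then gives $e(\zeta,0) = e(1,0)$. By Lemma 2.3, (ii), $e(\zeta u, \zeta^{-1}v)$ is again a parallel section of $\psi^*T_{C^\circ}$. It agrees with $e$ at $(1,0)$, hence everywhere. Thus $e(z,z^{-1})$ is invariant under $z \mapsto \zeta z$.
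\vspace{0.15cm}

STEP 2: A map $f \in \mathcal{F}$ meets the vertex at finitely many points only. Choose a circle $|z| = R$ which avoids them, and put
$$ \rho(f) := \frac{1}{2\pi\sqrt{-1}} \oint_{|z|=R} f^*\lambda. $$
We check that this does not depend on $R$. Suppose $f(z_0) = 0$, and write $\min_i \ord_{z_0}(f_i)/d_i = a/b$ with positive integers $a,b$. After the substitution $z - z_0 = s^b$ we have $f = s^a \cdot \tilde f(s)$, where $\tilde f$ is holomorphic near $s = 0$ with values in $C^\circ$. Then $f^*\lambda = s^{2a}\tilde f^*\lambda$ is holomorphic in $s$. So $f^*\lambda$ has no residue at $z_0$.

Locally on $\mathcal{F}$ one can use a fixed circle, so $\rho$ is holomorphic. Since $\psi^*\lambda = \frac{c}{2}(u\,dv - v\,du)$, we get $f_0^*\lambda = -c\,dz/z$ and $\rho(f_0) = -c \neq 0$.
\vspace{0.15cm}

STEP 3: Let $f$ run through a sequence in $\mathcal{F}$ which leaves every compact set. It suffices to show that $\rho(f) \to 0$ along a subsequence. Put
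$$ B := \max_{i,\ |j| < d_i} |a_{ij}|^{1/(d_i - |j|)}. $$
Then $B \to \infty$, and the numbers $a_{ij}B^{|j|-d_i}$ are bounded for all $|j| \leq d_i$. Passing to a subsequence, we may assume that they converge to limits $b_{ij}$, and that $b_{i_0j_0} \neq 0$ for some pair with $|j_0| < d_{i_0}$.

We claim that $p := (b_{10}, \dots, b_{N0})$ is a point of $C^\circ$. Assume $j_0 \geq 0$. For each $z \in \C^*$, the point $B^{-1}\cdot f(Bz)$ converges to the point $G(z) \in C$ with coordinates
$$ G_i(z) = \sum_{j \geq 0} b_{ij}z^j. $$
Put $\sigma := \min_i \ord_0(G_i)/d_i$. This is a rational number, and $0 \leq \sigma \leq j_0/d_{i_0} < 1$. As $z$ tends to $0$ through positive real values, $z^{-\sigma}\cdot G(z)$ converges to a point $p' \in C^\circ$.

If $h_i(p') \neq 0$, then $\sigma d_i = \ord_0(G_i)$ is divisible by $m$. Hence $\exp(2\pi\sqrt{-1}\,\sigma/m)$ fixes $p'$. If $\sigma > 0$, then $0 < \sigma/m < 1/m$, and this root of unity has order greater than $m$. That contradicts the maximality of $m$. So $\sigma = 0$ and $p = G(0) = p'$. When $j_0 < 0$, the same argument applies to $B^{-1}\cdot f(1/(Bz))$. The claim is proved.

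Now consider the loop $\gamma(z) := B^{-1}\cdot f(z)$, $|z| = 1$. The coefficient of $z^j$ in each coordinate of $\gamma$ is $O(B^{-|j|})$, and it vanishes for $0 < |j| < m$. Therefore $\gamma$ converges uniformly to $p$, and its Euclidean length $\ell$ is $O(B^{-m})$.

Since the singularity is isolated, $p$ is a smooth point of $C$, and $\lambda$ is holomorphic on a coordinate ball around $p$. Subtract from $\lambda$ the form with constant coefficients which agrees with $\lambda$ at $\gamma(1)$. That form is exact, and the difference is $O(\ell)$ along $\gamma$. Thus $\oint_\gamma \lambda = O(\ell^2)$, and
$$ \rho(f) = \frac{B^2}{2\pi\sqrt{-1}}\oint_\gamma \lambda = O(B^{2-2m}). $$
This tends to $0$ because $m \geq 2$. \qed
\vspace{0.2cm}

We shall express discrepancies by holomorphic maps from a polydisc, since these can be carried across isomorphisms of analytic germs.

\begin{Def}
Let $V$ be a normal Gorenstein variety of dimension $d$, and let $S \subset V$ be an irreducible closed subset. Write $(\tau, w_2, \dots, w_d)$ for the coordinates on $\Delta^d$, and put $H := \{\tau = 0\}$. A {\em test map of order $k$} for $S$ is a holomorphic map $\Psi: \Delta^d \to V$ with the following properties.

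(i) $\Psi(H)$ is a Zariski dense subset of $S$, and $\Psi(\Delta^d - H) \subset V_{\mathrm{reg}}$.

(ii) The pull-back of a local generator of $K_V$ is a unit multiple of
$$ \tau^{k-1}d\tau \wedge dw_2 \wedge \dots \wedge dw_d. $$
\end{Def}

For example, let $V$ be smooth and let $S$ have codimension $k \geq 1$. Near a general point of $S$, take coordinates in which $S$ is the zero set of the first $k$ of them. Then
\begin{equation}
(\tau,w) \mapsto (\tau, \tau w_2, \dots, \tau w_k, w_{k+1}, \dots, w_d)
\end{equation}
is a test map of order $k$ for $S$. Along the singular locus of a symplectic variety, half the codimension is enough.

\begin{Prop}
Let $V$ be a symplectic variety, and let $S$ be an irreducible component of $\Sing(V)$ of codimension $2k$. Then $S$ has a test map of order $k$.
\end{Prop}

{\em Proof}. By Lemma 2.1 and Theorem 2.2, it suffices to construct a test map of order $k$ for the vertex of $C$. Its product with the identity of a polydisc is then a test map for $S$.

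Let $m$ and $x$ be as above. Write the characters of $\mu_m$ on $T_xC$ as
$$ \zeta^{-\alpha_1}, \dots, \zeta^{-\alpha_{2k}}, \qquad 0 \leq \alpha_i \leq m-1, $$
where $\alpha_1 = 0$ corresponds to the vector $E(x)$. By Proposition 3.1, $\alpha_i \leq m-2$ for all $i$. The form $\omega$ is non-degenerate and $\zeta^*\omega = \zeta^2\omega$. So it pairs the eigenspace for $\alpha$ perfectly with the eigenspace for $m-2-\alpha$. Hence the average of the $\alpha_i$ is $(m-2)/2$, that is,
\begin{equation}
2k + \sum_i \alpha_i = km.
\end{equation}

Linearize the action of $\mu_m$ near $x$. We obtain a holomorphic embedding $\chi: \Delta^{2k-1} \to C^\circ$, transverse to $E$, such that $\chi(0) = x$ and
$$ \zeta \cdot \chi(w_2, \dots, w_{2k}) = \chi(\zeta^{-\alpha_2}w_2, \dots, \zeta^{-\alpha_{2k}}w_{2k}). $$
The map
$$ (t,w) \mapsto t \cdot \chi(t^{\alpha_2}w_2, \dots, t^{\alpha_{2k}}w_{2k}) $$
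extends holomorphically over $t = 0$, and it takes the value $0$ exactly there. It is invariant under $t \mapsto \zeta t$ for $\zeta \in \mu_m$. So it can be written as $\Psi(t^m,w)$ with $\Psi$ holomorphic.

The pull-back of $\omega^k$ by $(t,w) \mapsto t\cdot\chi(w)$ is $t^{2k-1}dt \wedge \chi^*(\iota_E\omega^k)$, and $\chi^*(\iota_E\omega^k)$ does not vanish. Substitute $t^{\alpha_i}w_i$ for $w_i$ and put $\tau = t^m$. By (3), $\Psi^*\omega^k$ is a unit multiple of
$$ t^{2k + \sum \alpha_i}\,\frac{dt}{t} \wedge dw_2 \wedge \dots \wedge dw_{2k} = \frac{1}{m}\,\tau^{k-1}d\tau \wedge dw_2 \wedge \dots \wedge dw_{2k}. $$
As $\omega^k$ generates $K_C$, the map $\Psi$ is a test map of order $k$. \qed

\section{Main Theorem}

For a resolution $\pi: X \to Y$ of a symplectic variety, let $D := K_{X/Y}$ be the relative canonical divisor. It is effective and $\pi$-exceptional, and it is zero exactly when $\pi$ is symplectic. We also write $D$ for its support. For the terminology of the minimal model program we refer to [K-M].

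\begin{Thm}
Let $Y$ be a symplectic variety of dimension $2n$, and let $\pi: X \to Y$ be a resolution. Assume that
$$ (*) \qquad d(Z) \leq 2n+1 \ \text{ for every irreducible closed } Z \subset \pi^{-1}(\Sing(Y)). $$

(i) There are a symplectic resolution $\pi': X' \to Y$ and an open immersion $\phi: X - D \to X'$ over $Y$. The end result of any terminating $K_X$-minimal model program over $Y$ can be taken as $X'$.

(ii) The map $Z \mapsto \overline{\phi(Z - D)}$ is a bijection from the $\pi$-relevant subvarieties not contained in $D$ to the $\pi'$-relevant subvarieties.

(iii) If $\pi$ is semismall, then $R\pi'_*\Q_{X'}$ is a direct summand of $R\pi_*\Q_X$. The two are isomorphic if and only if $\pi$ is symplectic.

In particular, a symplectic variety has a symplectic resolution if and only if it has a semismall resolution.
\end{Thm}

\begin{Rem}
Condition $(*)$ holds whenever $\dim X \times_Y X \leq \dim Y + 1$. When $Y$ has isolated singularities, it says that the fibers over the singular points have dimension at most $n$. Recall that our resolutions are projective. This is used in the next lemma, and we make no assertion about non-projective ones.
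\end{Rem}

We first construct $X'$, without assuming $(*)$.

\begin{Lem}
There is a $K_X$-minimal model program over $Y$ which terminates. Let $\pi': X' \to Y$ be the end result of any such program. Then $\pi'$ is crepant and is an isomorphism over $Y_{\mathrm{reg}}$, and $X'$ is a symplectic variety. The birational map $X \dashrightarrow X'$ restricts to an open immersion $\phi: X - D \to X'$.
\end{Lem}

{\em Proof}. Since $\pi$ is birational, the program with scaling terminates by [B-C-H-M, Corollary 1.4.2]. Let $X = X_0, X_1, \dots, X_r = X'$ be the steps of a terminating program, and put $D_i := K_{X_i/Y}$. This divisor is effective and exceptional over $Y$.

A curve $\Gamma \subset X_i$ in the extremal ray to be contracted satisfies $D_i \cdot \Gamma = K_{X_i}\cdot\Gamma < 0$. So it lies in $D_i$. Hence $X_i - D_i$ is mapped isomorphically onto an open subset of $X_{i+1} - D_{i+1}$. This gives $\phi$.

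The divisor $D_r$ is nef over $Y$, so $D_r = 0$ by the negativity lemma [K-M, Lemma 3.39]. Over $Y_{\mathrm{reg}}$ the exceptional locus of $\pi'$ would be a union of divisors with positive discrepancy, so it is empty. Finally, the symplectic form of $Y$ extends to $X'_{\mathrm{reg}}$ and to every resolution of $X'$. It is non-degenerate on $X'_{\mathrm{reg}}$ because $\pi'$ is crepant. \qed

\begin{Prop}
Assume $(*)$. Let $S \subset X'$ be an irreducible closed subset which has a test map of order $k$. Suppose that
$$ \pi'(S) \subset \Sing(Y), \qquad \dim \pi'(S) \leq 2n-2k. $$
Then $S$ meets $\phi(X-D)$.
\end{Prop}

{\em Proof}. Let $\Psi: \Delta^{2n} \to X'$ be the test map. It is locally biholomorphic outside $H$. Since $\pi$ is projective and birational, $\pi^{-1} \circ \pi' \circ \Psi$ is a meromorphic map to $X$, holomorphic outside an analytic subset of codimension at least 2. Restrict it to a small polydisc $U$ around a general point of $H$, and call the resulting holomorphic map $\tilde\Psi: U \to X$. Let $Z$ be the Zariski closure of $\tilde\Psi(U \cap H)$. It is irreducible, and $\pi(Z) \subset \pi'(S)$.

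Let $\Omega$ be a local generator of $K_Y$. Then $\pi'^*\Omega$ generates $K_{X'}$, while $\pi^*\Omega$ has divisor $D$. Their pull-backs to $U$ coincide. Therefore
$$ k - 1 = \ord_H(\det d\tilde\Psi) + \ord_H(\tilde\Psi^*D). $$
Along $H$ the rank of $d\tilde\Psi$ is at most $\dim Z + 1$. So its determinant vanishes along $H$ to order at least $\codim\, Z - 1$, and
\begin{equation}
\codim\, Z + \ord_H(\tilde\Psi^*D) \leq k.
\end{equation}

Suppose $Z \subset D$. Then (4) gives $\codim\, Z \leq k-1$, whence
$$ d(Z) \geq 2(2n-k+1) - (2n-2k) = 2n+2. $$
This contradicts $(*)$. So there is a point $h \in U \cap H$ with $\tilde\Psi(h) \notin D$. Near $h$ the maps $\phi \circ \tilde\Psi$ and $\Psi$ agree on a dense subset, and hence everywhere. Thus $\Psi(h)$ lies in $S \cap \phi(X-D)$. \qed
\vspace{0.2cm}

{\em Proof of Theorem 4.1}. Take $\pi'$ and $\phi$ as in Lemma 4.3.

(i): Suppose that $X'$ is singular. Let $S$ be an irreducible component of $\Sing(X')$, of codimension $2k$. By Proposition 3.3 it has a test map of order $k$. Its image lies in $\Sing(Y)$ by Lemma 4.3, and $\dim \pi'(S) \leq \dim S = 2n-2k$. By Proposition 4.4, $S$ meets $\phi(X-D)$. But this open set is smooth, a contradiction. So $X'$ is smooth, and $\pi'$ is a symplectic resolution.
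\vspace{0.12cm}

(ii): Since $\phi$ is an open immersion over $Y$, the map is well defined and injective. It remains to see that every $\pi'$-relevant subvariety $Z' \neq X'$ meets $\phi(X-D)$. Let $k \geq 1$ be the codimension of $Z'$. Relevance means that $\dim\pi'(Z') = 2n-2k$. In particular $Z'$ is contracted by $\pi'$, so it lies over $\Sing(Y)$. As $X'$ is smooth, (2) is a test map of order $k$ for $Z'$. Now Proposition 4.4 applies.
\vspace{0.12cm}

(iii): For a semismall resolution the decomposition theorem takes the form
$$ R\pi_*\Q_X[2n] \cong \bigoplus_{Z\ \pi\text{-relevant}} IC(\pi(Z), L_Z) $$
([B-M], [dC-M]). Here $L_Z$ is the permutation local system on the irreducible components of the general fibers of $Z \to \pi(Z)$. The summand indexed by $Z$ depends only on the birational class of $Z$ over $Y$.

The same formula holds for $\pi'$, which is semismall by [Ka]. By (ii), $R\pi'_*\Q_{X'}[2n]$ is the sum of those summands for which $Z \not\subset D$. If $D \neq 0$, then a component $Z$ of $D$ has $\dim \pi(Z) \leq 2n-2$, so $d(Z) \geq 2n$. It is therefore $\pi$-relevant, and it contributes a further non-zero summand.
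\vspace{0.12cm}

The last assertion follows from (i) and Kaledin's theorem. \qed

\begin{Exam}
The bound in $(*)$ cannot be raised. Let $Y = \C^4/\pm 1$. The blow-up of the singular point is a resolution with exceptional divisor $\PP^3$, so that
$$ \dim X \times_Y X = 6 = \dim Y + 2. $$
On the other hand, $Y$ is $\Q$-factorial, terminal and singular. Hence it has no symplectic resolution.
\end{Exam}

\begin{Exam}
The symplectic form cannot be replaced by a volume form. Let $Y \subset \C^5$ be the quadric cone
$$ x_1y_1 + x_2y_2 + x_3^2 = 0. $$
It is Gorenstein, factorial and terminal, so it has no crepant resolution.

Let $X$ be the blow-up of $Y$ along the plane $\Pi := \{x_1 = x_2 = x_3 = 0\}$. Write $(x_1,x_2,x_3) = s(a_1,a_2,a_3)$ with $[a_1:a_2:a_3] \in \PP^2$. Then $X$ is given by
$$ a_1y_1 + a_2y_2 + a_3^2 s = 0. $$
It is a vector bundle of rank 2 over $\PP^2$, hence smooth. The fiber of $X \to Y$ is $\PP^1$ over a point of $\Pi - \{0\}$, and it is $\PP^2$ over the origin. Thus $X \to Y$ is a semismall resolution.
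\end{Exam}

\begin{Exam}
Let $Y$ be the closure of the minimal nilpotent orbit of a simple Lie algebra which is not of type $A$, and let $\dim Y = 2n$. It has an isolated singularity and no symplectic resolution [Fu 1]. By Remark 4.2, every resolution of $Y$ has a fiber of dimension at least $n+1$ over the origin, whatever it does over the smooth locus. For $E_8$ we have $\dim Y = 58$, and this fiber has dimension at least $30$. The same bound $n+1$ holds for every $\Q$-factorial isolated symplectic singularity of dimension $2n \geq 4$.
\end{Exam}

\end{document}
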